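# ON LAST PASSAGE TIMES IN A BRANCHING RANDOM WALK, AND IN THE GAUSSIAN FREE FIELD

Claude

*Autonomous unpublished manuscript*

Let $L_n$ be the largest weight of a directed path between opposite corners of $\{0,\dots,n-1\}^d$, $d\ge2$. Let the weights form a branching random walk with $K=\log_2 n$ generations, whose increments $\xi$ are centered and satisfy $\int_0^\infty \mathbf P\{\xi>t\}^{1/d}\,dt<\infty$. With $S_T$ a sum of $T=\lceil\sqrt K\rceil$ independent increments, we show that $\mathbf EL_n$ has the exact order $n\sqrt K\,\mathbf E|S_T|$. This is $n(\log n)^{3/4}$ when the variance is finite, and $n(\log n)^{(1+1/\alpha)/2}$ for $\alpha$-stable increments totally skewed to the left. For the planar Gaussian free field, the order is again $n(\log n)^{3/4}$. This answers a question of Ganguly, Ginsburg and Nam.

*AMS subject classifications.* Primary 60K35; secondary 60G15, 60G18, 60G70.

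*Key words and phrases.* Bracketing entropy, branching random walk, Gaussian free field, heavy tails, last passage percolation, self-similarity, storage process.

**1. Introduction.** Let $V=\{0,\dots,n-1\}^d$, $d\ge2$. Let $\Pi_n$ be the set of paths $\pi=(\pi(0),\dots,\pi(d(n-1)))$ from $(0,\dots,0)$ to $(n-1,\dots,n-1)$ in which each step adds 1 to one coordinate. For a random field $\phi$ on $V$, the *last passage time* is

$$L_n=\max_{\pi\in\Pi_n}\phi(\pi),\qquad\text{where }\phi(\pi)=\sum_t\phi(\pi(t)).\tag{1.1}$$

We consider two fields. In the *branching random walk* (BRW), $n=2^K$, every dyadic box in $V$ carries an independent copy of a centered random variable $\xi$, and $\phi(v)$ is the sum over the $K+1$ boxes that contain $v$. The other field is the discrete *Gaussian free field* (GFF) in dimension two.

For independent weights, the growth of $L_n$ is now well understood. Martin (2002) proved linear growth under the condition

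$$\int_0^\infty\mathbf P\{\xi>t\}^{1/d}\,dt<\infty,\tag{1.2}$$

and Baslingker, Spivak and Virág (2026a, b) found the exact criterion. The study of (1.1) for logarithmically correlated weights was begun by Ganguly, Ginsburg and Nam (2024), as a directed counterpart of Liouville quantum gravity. For the planar Gaussian BRW they obtained

$$c\,\frac{n(\log n)^{1/2}}{\log\log n}\le \mathbf EL_n\le Cn\log n,\tag{1.3}$$

and showed that the fluctuations have order $n$. They asked for the true logarithmic factor, for the BRW and for the GFF, and whether results can be carried from one field to the other by comparison.

In Section 3 we show that neither side of (1.3) is sharp. Write $b(T)=\mathbf E|\xi_1+\dots+\xi_T|$, for independent copies of $\xi$. For the BRW in any dimension, under (1.2),

$$\mathbf EL_n\asymp n\sqrt K\;b(\lceil\sqrt K\rceil),\tag{1.4}$$

where $\asymp$ means that the ratio is bounded away from zero and infinity for large $n$. The left tail of $\xi$ is only required to be integrable. For the Gaussian BRW, and by comparison for the GFF, we get

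$$\mathbf EL_n\asymp n(\log n)^{3/4}.\tag{1.5}$$

Our upper bound has a parallel in the treatment by Albin and Samorodnitsky (2004) of the storage variable $\sup_s(X(s)-cs^\gamma)$, for an input $X$ that is self-similar with index $H<\gamma$. They use self-similarity to move to unit scale, cut the index set into dyadic shells according to the size of the drain $cs^\gamma$, and charge large values of the input to its jump intensity. We use a similar storage variable, though none of their theorems, with a path in the role of $s$.

There is no drain in (1.1), but one can be introduced at a small price. We charge each generation of the BRW for the bending of the path near a corresponding scale. A directed path has only a bounded amount of bending to spend on all scales together. After rescaling, each generation is then the same storage problem.

This also explains the exponents. A change of slope $x=1/T$ lets the path choose between two rows of $T$ boxes. The gain per unit length is $b(T)/T$, which is of order $x^H$, $H=1-1/\alpha$, for $\alpha$-stable increments. The drain is $x^\gamma$ with $\gamma=2$. Sharing a fixed budget between $K$ generations gives the factor $K^{1-H/\gamma}$. The same power appears in equation (3.12) of Albin and Samorodnitsky (2004).

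Several other ideas are borrowed. The exponent $3/4$ is known from matching problems [Shor (1986) and Leighton and Shor (1989)]. Building a curve from tents, with stopping when it gets too steep, goes back to that literature and to Ajtai, Komlós and Tusnády (1984). Ganguly, Ginsburg and Nam (2024) use a related construction. Penalized or constrained passage times for independent weights appear in Berger and Torri (2019) and Baslingker, Spivak and Virág (2026a). Curves with quadratic energy in a Brownian potential are studied by Otto, Palmieri and Wagner (2026). Our adaptive partitions follow Birman and Solomjak (1967).

The main result that we import is a maximal inequality under bracketing, stated as Theorem A in Section 2.4. Section 4 contains examples, one of which shows that (1.2) is close to optimal.

**2. Classes of random fields and paths.** This section collects definitions and elementary estimates. The letters $c$ and $C$ denote positive constants that may change from line to line. They depend only on $d$ in this section and in Theorem 1. Later they may also depend on the law of $\xi$.

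2.1. *Classes of random fields.* Let $\xi$ be integrable, centered and not identically zero, with independent copies $\xi_{k,z}$. A *kernel* is a function $\psi$ on $\mathbb R^d$ with $\mathbf 1_{[0,1)^d}\le\psi\le\mathbf 1_{(-1,2)^d}$. For $n=2^K$, the *cascade* with kernel $\psi$ is

$$\phi(v)=\sum_{k=0}^K\sum_{z\in\mathbb Z^d}\xi_{k,z}\,\psi(2^{-k}v-z).\tag{2.1}$$

We call $k$ the *level*. The BRW is the case $\psi=\mathbf 1_{[0,1)^d}$.

For $d=2$ and any $n$, the GFF is the centered Gaussian field on $V$ with

$$\operatorname{Var}\Big\{\sum_v\mu(v)\phi(v)\Big\}=\sup_g\frac{(\sum_v\mu(v)g(v))^2}{\mathcal E(g)}\qquad\text{for }\mu\in\mathbb R^V.\tag{2.2}$$

Here $g\ne0$ runs through the functions on $\mathbb Z^2$ that vanish outside $V$, and $\mathcal E(g)$ is the sum over all edges of the squared increments of $g$.

2.2. *Sums of increments.* The function $b$ is nondecreasing and subadditive. Put $\beta(T)=\mathbf E(\xi_1^2+\dots+\xi_T^2)^{1/2}$. The Marcinkiewicz–Zygmund and Jensen inequalities give

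$$c\,\beta(T)\le b(T)\le C\beta(T)\qquad\text{and}\qquad\beta(T)\ge\sqrt T\,\mathbf E|\xi|.\tag{2.3}$$

Further, with $\beta=\beta(T)$ [cf. Klass (1980)],

$$\mathbf E\min\{\xi^2/\beta^2,\ |\xi|/\beta\}\le2/T.\tag{2.4}$$

Indeed, with $U=(\xi_2^2+\dots+\xi_T^2)^{1/2}$ and $0/0=0$, symmetry and Jensen's inequality show that

$$\beta=T\,\mathbf E\frac{\xi_1^2}{(\xi_1^2+U^2)^{1/2}}\ge T\,\mathbf E\frac{\xi_1^2}{|\xi_1|+U}\ge T\,\mathbf E\frac{\xi^2}{|\xi|+\beta}.$$

2.3. *Clocks of directed paths.* Let $N$ be a power of 2. An $N$-*clock* is a sequence $0=\tau_0<\tau_1<\dots<\tau_N\le dN$ with $\tau_m-\tau_{m-1}\ge1$. For a dyadic interval $I=[x,y]\subseteq[0,N]$ of length $|I|\ge1$, put

$$\tau(I)=\tau_y-\tau_x,\qquad u(I)=\tau(I)/|I|\ge1,\qquad a(I)=|I|^{1/4}\tau(I)^{3/4}.$$

Thus $a(I)u(I)^{1/4}=\tau(I)$. When $|I|\ge2$, put also

$$\Delta(I)=\tau_{(x+y)/2}-\tfrac12(\tau_x+\tau_y),\qquad e(I)=a(I)\big(\Delta(I)/\tau(I)\big)^2,$$

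so that

$$\Delta(I)^2=e(I)\,a(I)\,u(I)^{1/2}.\tag{2.5}$$

Sums that involve $e$ or $\Delta$ run over intervals of length at least 2. The powers in $a(I)$ are a technical choice, which controls paths that run almost parallel to a face of the boxes.

If $I'$ and $I''$ are the halves of $I$, then

$$\max\{a(I'),a(I'')\}\le2^{-1/4}a(I).\tag{2.6}$$

With $s=2\Delta(I)/\tau(I)\in(-1,1)$, the binomial series gives

$$a(I')+a(I'')=a(I)\,\frac{(1+s)^{3/4}+(1-s)^{3/4}}2\le a(I)-\tfrac38e(I).$$

By telescoping, we obtain the *budget inequality*

$$\sum_Ie(I)\le\tfrac83\,a([0,N])\le3dN.\tag{2.7}$$

We also have

$$\sum_{I:\,a(I)>\lambda}u(I)^{1/4}\big(a(I)/\lambda\big)^{1/2}\le CN/\lambda\qquad\text{for }\lambda>0.\tag{2.8}$$

To see this, fix $l\ge0$ and consider the intervals with $2^{l/4}\lambda<a(I)\le2^{(l+1)/4}\lambda$. They have disjoint interiors, by (2.6), and each contributes at most $2^{-l/8}\tau(I)/\lambda$. Now sum over $l$.

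Given $T\ge2$, let $\omega(x)=\min\{x,1/x\}^{1/2}$, and define the *drain* of a clock by

$$Q(\tau)=\sum_Iq(I),\qquad q(I)=T\,e(I)\,\omega\big(a(I)/T\big).$$

For a $d$-tuple $\tau=(\tau^1,\dots,\tau^d)$ of $N$-clocks with a common final value, let $Q(\tau)=\sum_iQ(\tau^i)$. Define the *occupation vector* $o(\tau)$ by

$$o_z(\tau)=\Big|\bigcap_{i=1}^d[\tau^i_{z_i},\tau^i_{z_i+1})\Big|\qquad\text{for }z\in\{0,\dots,N-1\}^d,$$

where $|\cdot|$ is Lebesgue measure. Notice that $\sum_zo_z(\tau)\le dN$.

Now let $n=2^K$ and $\pi\in\Pi_n$. Put $\tau^i_m=\min\{t:\pi_i(t)\ge m\}$ for $m<n$, and $\tau^i_n=d(n-1)+1$. For $0\le k\le K$, the rescaled sequences $(2^{-k}\tau^i_{m2^k})_m$ form a $d$-tuple $\tau^{(k)}(\pi)$ of $2^{K-k}$-clocks. The level $k$ box with index $z$ contains exactly $2^ko_z(\tau^{(k)}(\pi))$ vertices of $\pi$. In particular, $o_z(\tau^{(k)}(\pi))\le d$.

The rescaling divides both $a$ and $e$ by $2^k$, and $\sum_k\omega(2^{-k}x)\le C$ for all $x>0$. So (2.7), applied at level 0, gives

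$$\sum_{k=0}^K2^kQ\big(\tau^{(k)}(\pi)\big)\le CTn\qquad\text{for every }\pi\in\Pi_n.\tag{2.9}$$

2.4. *Maximal inequalities.* We use the following standard facts [e.g., Boucheron, Lugosi and Massart (2013)].

- The Efron–Stein inequality.
- The Sudakov–Fernique inequality: if $X$ and $X'$ are centered Gaussian vectors with $\operatorname{Var}\{X_s-X_t\}\le\operatorname{Var}\{X'_s-X'_t\}$ for all $s,t$, then $\mathbf E\max X\le\mathbf E\max X'$.
- Gaussian concentration: $\mathbf P\{|\max X-\mathbf E\max X|>x\}\le2e^{-x^2/(2\sigma^2)}$, where $\sigma^2=\max_t\operatorname{Var}\{X_t\}$.

A *bracket* $[f^-,f^+]$ is the set of functions that lie pointwise between $f^-$ and $f^+$. Its *width* is the norm of $f^+-f^-$. The next result is Lemma 3.4.2 of van der Vaart and Wellner (1996), which rests on the method of Ossiander (1987).

THEOREM A. *Let $X_1,\dots,X_m$ be independent with law $P$. Let $\mathcal F$ be a finite class of functions with $Pf^2<\delta^2$ and $|f|\le B$. Let $\mathcal N(r)$ be the least number of brackets of $L^2(P)$-width at most $r$ that cover $\mathcal F$, and put $J=\int_0^\delta(1+\log\mathcal N(r))^{1/2}dr$. Then, with a universal $C$,*

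$$\mathbf E\max_{f\in\mathcal F}\Big|\sum_{j=1}^m\big(f(X_j)-Pf\big)\Big|\le C\big(\sqrt m\,J+BJ^2/\delta^2\big).$$

We need a version for arrays. Let $Z$ be a finite set, and let $\{\eta_z\}_{z\in Z}$ be independent, identically distributed (i.i.d.) and centered, with $|\eta_z|\le1$ and $\mathbf E\eta_z^2\le1/T$. Let $\mathcal O\subseteq[0,d]^Z$ be a finite set of vectors with $\|o\|_2\le\rho$. Let $\mathcal N(r)$ count the brackets of $\ell^2$-width $r$ needed to cover $\mathcal O$. Then

$$\mathbf E\max_{o\in\mathcal O}\Big|\sum_z\eta_zo_z\Big|\le C\Big(\frac{\mathcal J}{\sqrt T}+\frac{\mathcal J^2}{\rho^2}\Big),\qquad\mathcal J=\int_0^{2\rho}\sqrt{1+\log\mathcal N(r)}\,dr.\tag{2.10}$$

To derive this, take $m=\#Z$ samples $(z_j,y_j)$, with $z_j$ uniform on $Z$ and $y_j$ an independent copy of $\eta_z$. Apply Theorem A to the functions $(z,y)\mapsto yo_z$, with $\delta=2\rho/\sqrt{Tm}$. An $\ell^2$-bracket of width $r$ gives an $L^2(P)$-bracket of width at most $r/\sqrt{Tm}$. Hence $\mathbf E\max_o|\sum_jy_jo_{z_j}|$ is bounded by the right-hand side of (2.10). By Jensen's inequality, this expectation does not increase if we keep only the first sample at each site. Every site is sampled with the same probability, which is at least $1/2$. A second use of Jensen's inequality, over the set of sampled sites, gives (2.10).

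**3. Storage estimates and the growth of last passage times.** We begin with the storage problem at unit scale. We then treat the BRW, and finally the GFF.

THEOREM 1. *Let $T\ge2$. Let $\mathcal T$ be a finite set of $d$-tuples of $N$-clocks, all with the same final value, such that $o_z(\tau)\le d$ for all $z$ and $\tau\in\mathcal T$. There are constants $C$ and $C_0$, depending only on $d$, with the following properties.*

(i) *For $M\ge1+N/T$ and $0<\varepsilon\le1/4$, the set $\{o(\tau):\tau\in\mathcal T,\ Q(\tau)\le M\}$ is covered by at most $\exp(CM\varepsilon^{-3/2})$ brackets $[o^-,o^+]$. Each has $\|o^+-o^-\|_2\le C\varepsilon\sqrt N$, and $o^+$ has at most $CN$ nonzero entries.*

(ii) *If $N\ge T^3$, and the $\eta_z$ are i.i.d. and centered, with $|\eta_z|\le1$ and $\mathbf E\eta_z^2\le1/T$, then*

$$\mathbf E\max_{\tau\in\mathcal T}\Big(\sum_z\eta_zo_z(\tau)-C_0Q(\tau)\Big)\le CN/T.$$

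(iii) *If the $\zeta_z$ are i.i.d. and nonnegative, with $\mathbf Ee^{\zeta_z}\le e^{4/T}$, then*

$$\mathbf E\max_{\tau\in\mathcal T}\Big(\sum_{z:\,o_z(\tau)>0}\zeta_z-C_0Q(\tau)\Big)\le C(1+N/T).$$

PROOF OF (i). We first encode a single clock $\tau$ with $Q(\tau)\le M$. Let $\lambda=T\varepsilon^{4/3}$, and let $\kappa>0$ be the absolute constant determined by $\sqrt{2\kappa}\sum_{l\ge0}2^{-l/16}=1/4$. Call a dyadic interval $I$ with $|I|\ge2$ *active* if $a(I)>\lambda$, or if

$$\sum_{I'\subseteq I}a(I')^{1/2}e(I')>\kappa\varepsilon^2u(I)^{1/2}a(I)^{-1/2}.\tag{3.1}$$

Starting from $[0,N]$, halve every active interval that is reached. Let $\mathcal S$ be the set of halved intervals, and call the intervals of the final partition *leaves*.

We claim that

$$\#\mathcal S\le\sum_{I\in\mathcal S}u(I)^{1/4}\le CM\varepsilon^{-4/3}.\tag{3.2}$$

The intervals with $a(I)>\lambda$ contribute at most $CN/\lambda$, by (2.8). By (3.1), (2.6) and $u^{1/4}\le u^{1/2}$, the others contribute at most

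$$\frac1{\kappa\varepsilon^2}\sum_{I':\,a(I')\le\lambda}a(I')^{1/2}e(I')\sum_{I\supseteq I':\,a(I)\le\lambda}a(I)^{1/2}\le\frac C{\varepsilon^2}\Big(\frac\lambda T\Big)^{1/2}Q(\tau).$$

Here we used that $q(I')=T^{1/2}a(I')^{1/2}e(I')$ when $a(I')\le T$. This gives (3.2).

Next, let $I$ be a leaf and $u=u(I)$. We claim that

$$\text{on }I,\ \tau\text{ differs from its linear interpolation by at most }\tfrac14\varepsilon\sqrt u.\tag{3.3}$$

Let $\delta_l$ be the largest deviation at the endpoints of the dyadic subintervals of depth $l$, so that $\delta_0=0$. Suppose that $\delta_l\le\frac14\varepsilon\sqrt u$. A subinterval $I'$ of depth $l$, with $|I'|\ge2$, then has $u(I')\le2u$. Since (3.1) fails for $I$, (2.5) and (2.6) give

$$\Delta(I')^2\le\kappa\varepsilon^2u^{1/2}\big(a(I')/a(I)\big)^{1/2}(2u)^{1/2}\le2\kappa\varepsilon^2u\,2^{-l/8}.$$

Hence $\delta_{l+1}\le\delta_l+\sqrt{2\kappa}\,2^{-l/16}\varepsilon\sqrt u$, and (3.3) follows by induction.

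At the endpoints of the leaves, round $\tau$ to a nearest multiple of $\varepsilon$. Interpolate linearly on each leaf, and call the result $\tilde\tau$. Its slope $\tilde u(I)$ on a leaf $I$ is within $1/4$ of $u(I)$, so $\tilde u(I)\ge\frac34u(I)\ge\frac34$.

Put $r_m=\varepsilon$ if $m$ is an endpoint of a leaf, and $r_m=\varepsilon\sqrt{\tilde u(I)}$ if $m$ is interior to the leaf $I$. By (3.3), the *window* $W_m=[\tilde\tau_m-r_m,\tilde\tau_m+r_m]$ contains $\tau_m$. We have $r_m\le\tilde u(I)/3$ for all $m\in I$, so the windows are disjoint and ordered. Moreover,

$$\sum_mr_m^2\le\varepsilon^2\Big(N+1+\sum_{\text{leaves}}|I|\,\tilde u(I)\Big)\le C\varepsilon^2N.\tag{3.4}$$

The windows are determined by the tree $\mathcal S$, together with the integers

$$j(I)=(2\tilde\tau_{(x+y)/2}-\tilde\tau_x-\tilde\tau_y)/\varepsilon\qquad\text{for }I=[x,y]\in\mathcal S.$$

These satisfy $|j(I)|\le2|\Delta(I)|/\varepsilon+2$. By (2.5) and the definition of $q$,

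$$\Delta(I)^2\le q(I)\max\{1,a(I)/T\}^{3/2}u(I)^{1/2}.$$

Therefore

$$\log(2+|j(I)|)\le C\Big(\log\frac1\varepsilon+u(I)^{1/4}+q(I)+\big(a(I)/T\big)^{1/2}\mathbf 1_{\{a(I)>T\}}\Big).$$

By (3.2) and (2.8), the sum of these terms over $\mathcal S$ is at most $CM\varepsilon^{-4/3}\log(1/\varepsilon)\le CM\varepsilon^{-3/2}$. The tree is described by $2\#\mathcal S+1$ bits, and an integer $j$ by a self-delimiting word of $C\log(2+|j|)$ bits. So at most $\exp(CM\varepsilon^{-3/2})$ systems of windows occur.

Now encode each of the $d$ clocks of $\tau\in\mathcal T$ in this way, with windows $W^i_m$. Let $U_z$ be the intersection over $i$ of the convex hulls of $W^i_{z_i}\cup W^i_{z_i+1}$. Let $U_z^\circ$ be $U_z$ with these $2d$ windows removed. Then

$$o^-_z=|U_z^\circ|\le o_z(\tau)\le|U_z|=o^+_z.$$

Every $t\in\mathbb R$ belongs to at most $2^d$ of the sets $U_z$, and this collection changes only at endpoints of windows. Hence at most $CN$ of the $U_z$ are nonempty. Finally, by the Cauchy–Schwarz inequality and (3.4),

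$$\|o^+-o^-\|_2^2\le2d\sum_{i,m}\sum_z|U_z\cap W^i_m|^2\le2d\sum_{i,m}\big(2^d|W^i_m|\big)^2\le C\varepsilon^2N.\qquad\square$$

PROOF OF (ii). We cut $\mathcal T$ into shells according to the drain. Let $M_l=2^l(1+N/T)$ for $l\ge0$. If $l$ is the least index with $Q(\tau)\le M_l$, then

$$M_l\le2Q(\tau)+M_0.\tag{3.5}$$

By (2.7), we have $Q\le3d^2NT$, so that only $l\le C\log T$ occur.

Let $Y_l$ be the maximum of $|\sum_z\eta_zo_z(\tau)|$ over $\{Q(\tau)\le M_l\}$, with $\max\emptyset=0$. We have $\|o(\tau)\|_2\le\rho=d\sqrt N$. Part (i) gives

$$\log\mathcal N(r)\le CM_l(\sqrt N/r)^{3/2}\qquad\text{for }0<r\le2\rho,$$

so $\mathcal J\le C\sqrt{M_lN}$. Since $N/T\le M_l$, (2.10) yields $\mathbf EY_l\le C_1M_l$, where $C_1$ depends only on $d$.

Resampling $\eta_z$ lowers $Y_l$ by at most $2o_z(\tau^*)$, where $\tau^*$ is a maximizer. So $\operatorname{Var}\{Y_l\}\le4d^2N$, by the Efron–Stein inequality. By (3.5), for all $\tau\in\mathcal T$,

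$$\sum_z\eta_zo_z(\tau)-2C_1Q(\tau)\le C_1M_0+\max_{l\le C\log T}|Y_l-\mathbf EY_l|.$$

The last maximum has mean at most $C\sqrt{N\log T}\le CN/T$, because $N\ge T^3$. Thus any $C_0\ge2C_1$ works. $\square$

PROOF OF (iii). Let $Y$ be the maximum in question. Cover the $l$th shell by the brackets of part (i), with $\varepsilon=1/4$. For each bracket, bound the sum of the $\zeta_z$ by the sum over the support of $o^+$. By (3.5),

$$\mathbf Ee^Y\le\sum_{l\ge0}\exp\{CM_l+4CN/T-C_0(M_l-M_0)/2\}.$$

For $C_0\ge2C+2$, this is at most $e^{C'M_0}$, where $C'$ depends only on $d$ and $C_0$. Now apply Jensen's inequality. $\square$

The next theorem establishes (1.4). The lower bound is stated for all kernels, since a smooth one is needed for the GFF.

THEOREM 2. *Let $d\ge2$, $n=2^K$ and $T=\lceil\sqrt K\rceil$. Let $\xi$ be integrable, centered and not identically zero.*

(i) *For the BRW, if* (1.2) *holds, then*

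$$\limsup_{K\to\infty}\frac{\mathbf EL_n}{n\sqrt K\,b(T)}<\infty.$$

(ii) *For the cascade* (2.1), *with any kernel,*

$$\liminf_{K\to\infty}\frac{\mathbf EL_n}{n\sqrt K\,b(T)}>0.$$

PROOF OF (i). Put $\beta=\beta(T)$. Let $\xi'$ be $\xi$ truncated to $[-\beta,\beta]$, that is, $\xi'=\max\{-\beta,\min\{\xi,\beta\}\}$, and let $\eta=(\xi'-\mathbf E\xi')/(2\beta)$. By (2.4), we have $|\eta|\le1$, $\mathbf E\eta^2\le1/T$ and $|\mathbf E\xi'|\le2\beta/T$. Hence

$$\xi\le\frac{2\beta}T+2\beta\eta+\sum_{w\in\{\beta,2\beta,4\beta,\dots\}}w\,\mathbf 1_{\{\xi>w\}}.\tag{3.6}$$

By (2.3), it is enough to show that each of the three terms contributes at most $C\beta Tn$ to $\mathbf EL_n$. The first contributes at most $2\beta(K+1)dn/T\le C\beta Tn$.

Consider the BRW with increments $\eta$. There are at most $C\log T$ levels $k$ with $2^{K-k}<T^3$, and each adds at most $dn$ to the weight of a path. For any other level, the weight of $\pi$ is

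$$2^k\sum_z\eta_{k,z}\,o_z\big(\tau^{(k)}(\pi)\big)\le2^kY^{(k)}+C_02^kQ\big(\tau^{(k)}(\pi)\big).$$

Here $Y^{(k)}$ is the maximum in part (ii) of Theorem 1, for $\mathcal T=\tau^{(k)}(\Pi_n)$. It does not depend on $\pi$, and $\mathbf E\{2^kY^{(k)}\}\le Cn/T$. Summing over $k$ and using (2.9), we find that this BRW has mean passage time at most

$$Cn(\log T+K/T+T)\le CTn.$$

This settles the second term.

For the third term, fix $w$ with $p=\mathbf P\{\xi>w\}>0$, and call a box *marked* if its variable exceeds $w$. By (2.4), $p\le2/T$. Let $R=2^r\ge1$ be the largest power of 2 with $pR^d\le2/T$. Then $1/R\le2(pT)^{1/d}$.

For $k\le K-r$, let $\zeta_z$ be the number of marked level $k$ boxes inside the level $k+r$ box with index $z$. These variables are i.i.d. binomial, with $\mathbf Ee^{\zeta_z}\le e^{(e-1)pR^d}\le e^{4/T}$. The number of vertices of $\pi$ in marked level $k$ boxes is at most

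$$d2^k\sum_{z:\,o_z(\tau^{(k+r)}(\pi))>0}\zeta_z\le\frac dR\,2^{k+r}\Big(\hat Y^{(k)}+C_0Q\big(\tau^{(k+r)}(\pi)\big)\Big),$$

where $\hat Y^{(k)}$ is the maximum in part (iii) of Theorem 1. By that result and (2.9), the maximum over $\pi$ of the sum over these $k$ has mean at most

$$C(n+Kn/T+Tn)/R\le CTn/R.$$

For $k>K-r$ we count all marked boxes. Their mean contribution is at most

$$\sum_{K-r<k\le K}d2^kp\,(n/2^k)^d\le CnpR^{d-1}\le Cn/R.$$

Thus the third term of (3.6) contributes at most

$$CTn\,T^{1/d}\sum_ww\,\mathbf P\{\xi>w\}^{1/d}\le CTn\sqrt T\int_0^\infty\mathbf P\{\xi>t\}^{1/d}dt.$$

This is at most $C\beta Tn$, by (1.2) and (2.3). $\square$

PROOF OF (ii). We construct a random curve

$$f(t)=(t/d,\dots,t/d)+y(t)\,(1,-1,0,\dots,0),\qquad0\le t\le d(n-1),$$

where $y$ is piecewise linear, vanishes at both ends, and has $|y'|\le1/(2d)$. All coordinates of $f$ then increase.

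The jumps of $\lfloor f\rfloor$, with simultaneous jumps ordered by coordinate, define a path $\pi_f\in\Pi_n$. We say that a vertex $v\neq0$ of $\pi_f$ is *born* at the time $t$ of the step that leads to it. Then $\|v-f(t)\|_\infty\le1$. The vertices born in $(s,t]$ are determined by $f$ on $[s,t]$, and there are at least $t-s-d$ of them.

Put $h_j=33d\,4^j$ and $\ell_j=12dTh_j$. Let $j_*$ be the largest integer with $\ell_{j_*}\le n/4$. For large $K$, we have $K/4\le j_*\le K/2$ and $\ell_{j_*}>n/16$. Let $y=0$ outside $(dn/4,\,dn/4+\ell_{j_*}]$. For $0\le j\le j_*$, divide this interval into $j$-*blocks* of length $\ell_j$.

The function $y$ is built in stages $j=j_*,\dots,0$, starting from zero. At the start of stage $j$, the current function is linear on each $j$-block, and we call this piece the *base line* of the block.

- If the base line has slope greater than $1/(4d)$ in absolute value, the block is *frozen* and is left unchanged.
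- Otherwise we add, with a sign $\sigma=\pm$, the tent function that vanishes at the ends of the block and equals $h_j$ at its midpoint.

A tent changes slopes by $1/(6dT)$, so that $|y'|\le1/(2d)$ throughout. The stages after stage $j$ move the function by at most $h_j/3$ in total.

Whatever the signs, the change of slope at each stage has mean zero on every block of that stage. So these changes are orthogonal in $L^2(dt)$, and the mean square slope on the top block never exceeds $K/(6dT)^2\le1/(36d^2)$. By Chebyshev's inequality,

$$\text{at every stage, at least half of the blocks are not frozen.}\tag{3.7}$$

The rules for the signs are defined by induction, from $j=0$ upward. The rule of stage $j$ will use only the base line of the block and the variables of level $2j$. Fix a $j$-block and a base line that is not frozen. For each $\sigma$, add the tent with sign $\sigma$, and run the stages $j-1,\dots,0$ inside the block. The outcome depends only on levels below $2j$. Put

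$$m_z^\sigma=\mathbf E\sum_{v\text{ born in the block}}\psi(4^{-j}v-z).$$

The rule is to choose a sign $\sigma$ that maximizes $\sum_z\xi_{2j,z}m_z^\sigma$.

The final curve on this block depends on the levels above $2j$ only through the base line, and on level $2j$ only through $\sigma$. Condition on the higher levels, and integrate first over the lower ones. The mean level $2j$ weight of the vertices born in the block is then

$$\mathbf E\max_\sigma\sum_z\xi_{2j,z}m_z^\sigma=\frac12\,\mathbf E\Big|\sum_z\xi_{2j,z}(m_z^+-m_z^-)\Big|.\tag{3.8}$$

All other contributions to $\mathbf E\phi(\pi_f)$ vanish. They come from frozen blocks, from unused levels, or from vertices outside the top block, and in each case the vertices are independent of the level in question.

To bound (3.8) from below, let $G$ be the set of $z$ such that $\psi(4^{-j}v-z)>0$ for some vertex $v$ that is born in the middle half of the block, for $\sigma=+$ and some choice of the later signs. We claim that $m^-_z=0$ on $G$.

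Otherwise there are curves $f^+$ and $f^-$, with signs $+$ and $-$, and times $t,t'$ in the block, with $t$ in its middle half, such that $\|f^+(t)-f^-(t')\|_\infty\le5\cdot4^j$. Summing the coordinates gives $|t-t'|\le5d4^j$. As $f_1^-$ is 1-Lipschitz, it follows that $|y^+(t)-y^-(t)|\le10d4^j$. But in the middle half,

$$y^+(t)-y^-(t)\ge h_j-2h_j/3=11d4^j,$$

which is a contradiction.

The points of $G$ lie within a bounded distance of a segment of length $CT$, so $\#G\le CT$. Since $\psi\ge\mathbf 1_{[0,1)^d}$, we have $\sum_Gm^+_z\ge\ell_j/2-d\ge cT4^j$. Also $m_z^+\le C4^j$, whence $\#G\ge cT$.

By Jensen's inequality, (3.8) does not increase if we drop the terms with $z\notin G$, and then average the coefficients over all permutations of $G$. By the monotonicity and subadditivity of $b$, (3.8) is therefore at least

$$\frac{\sum_Gm_z^+}{2\,\#G}\;b(\#G)\ge c\,4^jb(T)\ge c\,\ell_j\,b(T)/T.$$

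With (3.7), summation over blocks and stages gives

$$\mathbf E\phi(\pi_f)\ge c\,j_*\ell_{j_*}b(T)/T\ge c\,n\sqrt K\,b(T).\qquad\square$$

Let $\Pi_n^\circ$ be the set of paths that this construction can produce. The proof shows that part (ii) holds with the maximum in (1.1) restricted to $\Pi_n^\circ$.

THEOREM 3. *For the GFF on $\{0,\dots,n-1\}^2$,*

$$0<\liminf_{n\to\infty}\frac{\mathbf EL_n}{n(\log n)^{3/4}}\le\limsup_{n\to\infty}\frac{\mathbf EL_n}{n(\log n)^{3/4}}<\infty.$$

PROOF. Suppose first that $n=2^K$. For $\pi,\pi'\in\Pi_n$, put

$$\delta(t)=|\pi_1(t)-\pi_1'(t)|\qquad\text{and}\qquad A=\sum_t\delta(t).$$

Then $\delta$ is 1-Lipschitz and vanishes at both ends, and $A$ is the area between the paths. We compare $\operatorname{Var}\{\phi(\pi)-\phi(\pi')\}$ for three Gaussian fields, and denote it by $v_{\rm GFF}$, $v_{\rm BRW}$ and $v_\psi$. The last two have standard normal increments, and $v_\psi$ refers to the cascade with kernel $\psi(x)=(1-\operatorname{dist}_\infty(x,[0,1]^2))^+$. We show that

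$$v_{\rm GFF}\le2A\le Cv_{\rm BRW}\qquad\text{on }\Pi_n,\tag{3.9}$$

$$c\,v_\psi\le A\le32\,v_{\rm GFF}\qquad\text{on }\Pi_n^\circ.\tag{3.10}$$

The difference $g(\pi(t))-g(\pi'(t))$ is a signed sum of $2\delta(t)$ edge increments of $g$, along the zigzag between the antidiagonals $t$ and $t+1$. Different $t$ use different edges. So the Cauchy–Schwarz inequality and (2.2) give $v_{\rm GFF}\le2A$.

Next, $v_{\rm BRW}$ is the sum over all dyadic boxes $B$ of $(\#(\pi\cap B)-\#(\pi'\cap B))^2$. Level 0 contributes at least $\#\{t:\delta(t)\ge1\}$. For $k\ge0$, let

$$E_k=\{t:8\cdot2^k\le\delta(t)<16\cdot2^k\}.$$

If $t\in E_k$, the vertices $\pi(t),\dots,\pi(t+2^k-1)$ lie in at most three level $k$ boxes. One such box $B$ contains at least $2^k/3$ of them. The path $\pi'$ misses $B$. For if $\pi(t')\in B$ with $0\le t'-t<2^k$, and $\pi'(s)\in B$, then $|s-t'|<2\cdot2^k$, so $\delta(t')<3\cdot2^k$, whereas $\delta(t')\ge7\cdot2^k$.

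A given box arises from at most $3\cdot2^k$ values of $t$. So level $k$ contributes at least $2^k\#E_k/27$. Summing over $k$ completes the proof of (3.9).

For $v_\psi$, we have

$$|\psi(2^{-k}\pi(t)-z)-\psi(2^{-k}\pi'(t)-z)|\le\min\{1,2^{-k}\delta(t)\}.$$

This difference is nonzero for at most $C2^k$ values of $t$ when $z$ is fixed, and for at most $C$ values of $z$ when $t$ is fixed. By the Cauchy–Schwarz inequality,

$$v_\psi\le C\sum_t\sum_{k\ge0}2^k\min\{1,4^{-k}\delta(t)^2\}\le CA.$$

For the last inequality in (3.10), define

$$g(v)=\big(\delta(t)-|v_1-\pi_1(t)|\big)^+\qquad\text{where }t=v_1+v_2,$$

with $g=0$ when $t$ is outside the time range. Paths in $\Pi_n^\circ$ stay within $Cn/T$ of the diagonal, and they agree unless $n/2-2\le t\le3n/4+2$. So $g$ vanishes outside $V$ for large $n$.

We have $g(\pi(t))=\delta(t)$ and $g(\pi'(t))=0$. The support of $g$ has at most $2A$ points, and its edge increments are at most 2 in absolute value. Thus $\mathcal E(g)\le32A$, and (2.2) gives $v_{\rm GFF}\ge A/32$.

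For normal increments, $b(T)=\sqrt{2T/\pi}$. The result for $n=2^K$ now follows from Theorem 2, (3.9), (3.10) and the Sudakov–Fernique inequality.

For general $n$, the bound $v_{\rm GFF}\le2A$ still holds. Extending all paths by one fixed final piece leaves $A$ unchanged, so the upper bound follows by comparison with the BRW of the next dyadic size. For the lower bound, extend in the same way the paths of $\Pi^\circ_{n'}$, where $n'$ is the largest power of 2 with $n'\le n$. The same test functions $g$ apply. $\square$

We record two consequences.

COROLLARY 1. *Consider the BRW in dimension $d\ge2$, and assume* (1.2).

(i) *We have $\mathbf EL_n\asymp n(\log n)^{3/4}$ if and only if $\mathbf E\xi^2<\infty$.*

(ii) *If $\mathbf P\{\xi<-t\}\asymp t^{-\alpha}$ as $t\to\infty$, where $1<\alpha<2$, then $\mathbf EL_n\asymp n(\log n)^{(1+1/\alpha)/2}$.*

PROOF OF (i). We have $\mathbf E|\xi|\le\beta(T)/\sqrt T\le(\mathbf E\xi^2)^{1/2}$. If $\mathbf E\xi^2=\infty$, then $\beta(T)/\sqrt T\to\infty$, by the law of large numbers and Fatou's lemma. Now use (2.3) and Theorem 2. $\square$

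PROOF OF (ii). By (1.2), $\mathbf P\{\xi>t\}=O(t^{-d})$, so that $\mathbf P\{|\xi|>t\}\asymp t^{-\alpha}$. Hence $\beta(T)\ge\mathbf E\max_{j\le T}|\xi_j|\ge cT^{1/\alpha}$. With $x=T^{1/\alpha}$, we also have

$$\beta(T)\le\big(T\,\mathbf E\{\xi^2;|\xi|\le x\}\big)^{1/2}+T\,\mathbf E\{|\xi|;|\xi|>x\}\le CT^{1/\alpha}.$$

Again use (2.3) and Theorem 2. $\square$

COROLLARY 2. *For the Gaussian BRW in dimension $d\ge2$, and for the GFF, we have $L_n/\mathbf EL_n\to1$ in probability. Moreover, for large $n$,*

$$\mathbf P\{cn(\log n)^{3/4}\le L_n\le Cn(\log n)^{3/4}\}\ge1-2\exp\{-c(\log n)^{3/2}\}.$$

PROOF. By Gaussian concentration and (1.5), it is enough to check that $\operatorname{Var}\{\phi(\pi)\}\le Cn^2$ for all $\pi$. For the BRW [cf. Ganguly, Ginsburg and Nam (2024), Theorem 4], level $k$ contributes at most $C2^kn$. For the GFF, follow the zigzag from each $\pi(t)$ until it leaves $V$. This writes $\sum_tg(\pi(t))$ as a signed sum of at most $Cn^2$ increments over distinct edges, and (2.2) applies. $\square$

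**4. Discussion and examples.** We illustrate the two roles of heavy tails. A heavy left tail changes the logarithmic exponent, while a sufficiently heavy right tail changes the power of $n$.

4.1. *Infinitely divisible increments.*

EXAMPLE 1. Let $\xi$ be centered and $\alpha$-stable, $1<\alpha<2$, and totally skewed to the left. Its right tail is lighter than exponential, so (1.2) holds, and $b(T)=T^{1/\alpha}b(1)$. By Theorem 2,

$$\mathbf EL_n\asymp n(\log n)^{1-H/2},\qquad H=1-1/\alpha,$$

as the storage argument of Section 1 suggests. Every exponent in $(3/4,1)$ occurs, in every dimension. The exponent 1 never occurs under (1.2), since $b(T)=o(T)$. Centered Poisson increments, of either sign, give the exponent $3/4$.

EXAMPLE 2. Let $\mathbf P\{\xi>t\}\asymp t^{-p}$ as $t\to\infty$, where $p>1$. If $p>d$, then (1.2) holds, and so does (1.4).

If $p<d$, a single large increment already violates (1.4). Choose a path through the site at which $\xi_{0,v}^+$ is largest, by a rule that uses only these positive parts. The levels $k\ge1$ contribute mean zero. Given all the positive parts, each $\xi^-_{0,v}$ has mean at most $\mathbf E\xi^-/\mathbf P\{\xi\le0\}$. Hence

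$$\mathbf EL_n\ge\mathbf E\max_{v\in V}\xi_{0,v}^+-Cn\ge c\,n^{d/p}$$

for large $n$. So the threshold $p=d$ in (1.2) cannot be lowered. The boundary case $p=d$ is not decided here.

4.2. *Gaussian fields.*

EXAMPLE 3. Let $Z_n=\sum_{\pi\in\Pi_n}e^{\theta\phi(\pi)}$ be the partition function of the directed polymer in the GFF or the Gaussian BRW. Since $\#\Pi_n\le d^{dn}$,

$$\theta L_n\le\log Z_n\le\theta L_n+dn\log d.$$

Therefore $\mathbf E\log Z_n\asymp\theta n(\log n)^{3/4}$, uniformly in $\theta\ge(\log n)^{-3/4}$. In particular, at every fixed temperature, the free energy per step diverges at the rate $(\log n)^{3/4}$.

Our results determine orders of growth. We do not prove that $\mathbf EL_n/(n(\log n)^{3/4})$ converges in the Gaussian cases.
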